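\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Derandomizing Minimum Cut Problems in Dynamic Streams:\\ An Algorithm and a Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether minimum cut problems need randomness in graph streams with insertions and deletions. For global minimum cut they do not: we give a deterministic algorithm that finds an exact minimum cut of a weighted graph in $\tO(n)$ space and polylogarithmically many passes. No deterministic algorithm with $O(n^{1.99})$ space and this many passes was known. For minimum $s$-$t$ cut they do: every deterministic $p$-pass $\alpha$-approximation needs $\Omega(n^2/(\alpha^3p^{10}\log^2 n))$ bits, whereas a randomized algorithm obtains a $1.01$-approximation in one pass and $\tO(n)$ space. Both results also hold in the cut query model, with rounds of adaptivity in place of passes.
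\end{abstract}

\section{Introduction}

Algorithms for graph streams with deletions rely heavily on random bits. Since the work of Ahn, Guha and McGregor~\cite{AGM}, the standard approach to cut problems has been to keep a random linear sketch of the graph and to extract a cut sparsifier from it. It is natural to ask how much of this randomness is necessary.

Agarwala and Varma~\cite{AV} approached this question through pseudodeterminism~\cite{GG}, which requires a randomized algorithm to return the same solution in most runs. They gave pseudodeterministic algorithms for minimum $s$-$t$ cut and for global minimum cut. For the latter they obtained $\tO(n)$ space and $O(\log^2n)$ passes, and pointed out that no deterministic algorithm was known with polylogarithmically many passes, even in $O(n^{1.99})$ space. We study the deterministic complexity of both problems and find that they behave in opposite ways.

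\subsection{Deterministic Global Minimum Cut Algorithm}

The input is an undirected graph on $n$ vertices with integer weights at most $W$, and $\tO$ hides powers of $\log(nW)$. The graph arrives as a \emph{dynamic stream}. Each update adds a positive or negative integer to the weight of an edge, and no weight ever becomes negative. In particular, a deletion names the weight that it removes.

Mukhopadhyay and Nanongkai~\cite{MN} gave a randomized streaming algorithm for global minimum cut with $\tO(n)$ space and $O(\log n)$ passes. The algorithm of~\cite{AV} is built on it, and Kenneth-Mordoch~\cite{KM1} obtained a two-pass pseudodeterministic algorithm for unweighted graphs. We remove the randomness altogether.

\begin{theorem}\label{thm:global}
There is a deterministic dynamic streaming algorithm that finds an exact global minimum cut of a weighted graph using $\tO(n)$ space and $O(\log^7(nW))$ passes.
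\end{theorem}

The space bound includes all working memory. The running time is exponential, as the model permits, and we have not optimized the logarithmic factors.

\subsection{Lower Bound for Minimum $s$-$t$ Cut}

Computing a weighted minimum $s$-$t$ cut \emph{exactly} in $p$ passes needs $\Omega(n^2/p^5)$ space, even with randomness~\cite{ACK}. Approximating it is easy if we have randomness or if there are no deletions. For polynomially bounded weights and constant $\varepsilon$, a $(1+\varepsilon)$-cut sparsifier can be built in one pass and $\tO(n)$ space, with randomness in dynamic streams~\cite{CKL,LMW} and deterministically in insertion-only streams (see~\cite{McG}). We show that with deletions and without randomness, even a crude approximation is hard.

\begin{theorem}\label{thm:st}
Let $\alpha,p\ge1$. Every deterministic $p$-pass dynamic streaming algorithm that approximates the minimum $s$-$t$ cut value within a factor $\alpha$ uses
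\[
\Omega\left(\frac{n^2}{\alpha^3p^{10}\log^2n}\right)
\]
bits of space. This holds for streams of polynomially many unit updates.
\end{theorem}

Thus a constant approximation in $O(n^{1.99})$ space takes $n^{\Omega(1)}$ passes without randomness and one pass with it. The bound also applies to constructing cut sparsifiers. A polynomial loss in $p$ is unavoidable: one can read the edges in $p$ batches and feed them to an insertion-only sparsifier, using $\tO(n^2/p+n)$ space. Our hard instances are multigraphs, or equivalently weighted graphs. We do not prove the bound for simple unweighted graphs or for pseudodeterministic algorithms.

\subsection{Cut Query Model}

In this model an oracle returns the weight of any requested cut, and a \emph{round} is a batch of queries made together. Global minimum cut takes $\tO(n)$ randomized or pseudodeterministic queries~\cite{MN,AV}. Deterministically, Anand, Saranurak and Wang~\cite{ASW} used $\tO(n^{5/3})$ queries for simple graphs. Kenneth-Mordoch~\cite{KM2} improved this to $\tO(n^{3/2})$, and Lee~\cite{Lee} obtained $\tO(n^{3/2})$ for arbitrary nonnegative real weights. Our results separate the two problems by the number of rounds they need.

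\begin{theorem}\label{thm:query}
For graphs with polynomially bounded integer weights:
\begin{enumerate}
\item a global minimum cut can be found deterministically with $\tO(n)$ cut queries in $O(\log^7n)$ rounds;
\item every deterministic $p$-round $\alpha$-approximation of the minimum $s$-$t$ cut value makes $\Omega(n^2/(\alpha^3p^{10}\log^3n))$ cut queries.
\end{enumerate}
\end{theorem}

\subsection{Our Techniques}

The hard graph for Theorem~\ref{thm:st} is a path of dense random layers from $s$ to $t$, which may be broken in the middle. The adversary reveals one layer at each end per pass. The change from one graph to the next has mean zero along every row, so it is almost orthogonal to anything the algorithm has measured so far. A long block of random $\pm1$ updates lets the adversary make this change after a pass is over, without altering the memory states of that pass. Extracting linear structure from a streaming algorithm goes back to Li, Nguyen and Woodruff~\cite{LNW}, and doing so with many independent random updates to Hosseini, Lovett and Yaroslavtsev~\cite{HLY}. Our handling of edges about which the algorithm knows too much resembles the density restoration of~\cite{GPW}.

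By Theorem~\ref{thm:st}, our algorithm cannot use a sparsifier. Instead it builds a function that bounds \emph{every} cut from above and is accurate on \emph{small} cuts. It halves the error of this function repeatedly. The main step samples vertices with a small-bias hash family. The sample either shows that many vertices are almost never on the minority side of a small cut, or reveals a sparse set of heavy edges. The second outcome can occur only a few times, by an entropy argument in the spirit of the cut-matching game of~\cite{KKOV}.

The surrounding framework follows earlier work. That a small cut splits well-connected clusters in a very unbalanced way is central to the deterministic algorithms of~\cite{Li,HLRW}, and Lee~\cite{Lee} also works with an object that is accurate only on small cuts. Our last step is Karger's tree packing~\cite{Karger00} combined with the Monge matrix search of~\cite{MN,GMW}.

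\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and lists the standard facts we use. Section~\ref{sec:st} proves the lower bound. Section~\ref{sec:global} gives the global minimum cut algorithm in terms of queries. Section~\ref{sec:models} derives Theorems~\ref{thm:global} and~\ref{thm:query}.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,w)$ be a weighted graph. An \emph{edge} is any pair of vertices, possibly of weight zero. For a set $F$ of edges and $S\subseteq V$, let $c_F(S)$ be the weight of the edges of $F$ with exactly one endpoint in $S$. We write $c(S)$ when $F$ contains all edges, and $\lambda$ for the minimum of $c(S)$ over $\emptyset\ne S\subsetneq V$. Degrees are weighted. An edge of integer weight may be viewed as that many parallel unit edges.

\begin{fact}[\cite{KS,Karger99}]\label{fact:karger}
Consider a multigraph with at most $n$ vertices and minimum cut $\lambda\ge1$. For each constant $a$, it has $n^{O(1)}$ cuts of weight at most $a\lambda$. If every unit edge is kept independently with probability at least $\min\{1,C\log n/\lambda\}$, for a suitable constant $C$, then the result is connected with probability at least $2/3$.
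\end{fact}

\begin{fact}[\cite{NW}]\label{fact:nw}
A multigraph with minimum cut $2\lambda$ has $\lambda$ edge-disjoint spanning trees.
\end{fact}

\begin{fact}[\cite{AGHP}]\label{fact:hash}
For every $k$ there is an explicit family of $(k\log n)^{O(1)}$ functions $h:[n]\to\{-1,1\}$ such that $|\E_h[h(u)h(v)]|\le1/k$ for all $u\ne v$.
\end{fact}

\begin{fact}[\cite{Rio}]\label{fact:rio}
If $Y_1,Y_2,\dots$ are martingale differences and $q\ge2$, then $\|\sum_jY_j\|_q^2\le(q-1)\sum_j\|Y_j\|_q^2$.
\end{fact}

\section{Lower Bound for Minimum $s$-$t$ Cut}\label{sec:st}

This section proves Theorem~\ref{thm:st}. The vertex set is $[n]\cup\{s,t\}$, with $n$ large. Let $E$ be the set of pairs in $[n]$, and let $N=|E|$. Fix a deterministic $p$-pass algorithm whose state has $\sigma\ge1$ bits. Its transitions may be arbitrary, and its output is a function of its last state. Set
\[
\ell=p+1,\qquad \beta=\frac1{400\alpha\ell^2},\qquad \theta=\Big(\frac{\beta}{100p\ln n}\Big)^2,\qquad Q=n^7,\qquad T=2NQ .
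\]
We show that the algorithm fails if
\begin{equation}\label{eq:space}
\sigma\le\frac{\beta\theta n^2}{4p^2}=\Theta\Big(\frac{n^2}{\alpha^3p^{10}\log^2n}\Big).
\end{equation}
Since $\sigma\ge1$, this assumption implies $p\le n^{1/5}$ and $\theta\ge n^{-2}$.

\subsection{Layered Graphs}

Give each $u\in[n]$ an independent uniform \emph{layer} $a_u\in\{\pm1,\dots,\pm\ell\}$. For layers $i,j$, let $K_\ell(i,j)=1$ if $|i-j|=1$ or $i=j=\pm\ell$, and let it be $0$ otherwise. This describes two disjoint paths of layers, one positive and one negative.

For $1\le r\le p$, obtain the symmetric matrix $K_r$ by averaging $K_\ell$ over the $m=2(\ell-r)$ layers of absolute value more than $r$. Explicitly, for $|i|\le|j|$,
\[
K_r(i,j)=\begin{cases}
K_\ell(i,j)&\text{if }|j|\le r\text{ or }|i|<r,\\
1/m&\text{if }|i|=r<|j|,\\
(2m-2)/m^2&\text{if }|i|>r.
\end{cases}
\]
Define $g^r\in[0,1]^E$ by $g^r_{uv}=K_r(a_u,a_v)$. It is determined by the layers $\pm1,\dots,\pm r$. In $g^p$ the two paths meet in the middle, and in $g^{p+1}$ they do not.

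In every $K_r$, rows $\pm1$ sum to $1$ and all other rows sum to $2$. Hence $K_{r+1}-K_r$ has zero row sums. It also vanishes unless $|i|,|j|\ge r$.

\begin{claim}\label{cl:chaos}
Let $1\le r\le p$, and condition on the contents of all layers $i$ with $|i|<r$. For any fixed $b\in\mathbb R^E$, with probability at least $1-n^{-10}$,
\[
|\langle b,\,g^{r+1}-g^r\rangle|\le30\ln n\cdot\|b\|_2 .
\]
\end{claim}

\begin{proof}
The remaining vertices have independent layers, uniform on $\{i:|i|\ge r\}$, and only they contribute. Write the inner product as $\sum_vY_v$, where $Y_v=\sum_{u<v}b_{uv}(K_{r+1}-K_r)(a_u,a_v)$. As the row sums are zero, the $Y_v$ are martingale differences. For the same reason, once $a_v$ is fixed, the terms of $Y_v$ are independent with mean zero. Applying Fact~\ref{fact:rio} twice gives $\|\sum_vY_v\|_q\le q\|b\|_2$. Now use Markov's inequality with $q=10\ln n$.
\end{proof}

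\subsection{The Adversary}

The stream consists of a head, then blocks $p,p-1,\dots,1$ in this order, and then a tail.
\begin{itemize}
\item The \emph{head} adds $pT$ to every $e\in E$.
\item A \emph{block} has $T$ \emph{slots}. A slot holds a vector in $\{-1,1\}^E$, given as $N$ unit updates.
\item The \emph{tail} adds $\lceil Q(g^1_e+\beta)\rceil$ to every $e\in E$. It joins $s$ to each vertex of layer $1$, and $t$ to each vertex of layer $-1$, with weight $nQ$. Finally it subtracts $pT$ from every $e\in E$.
\end{itemize}
This takes polynomially many unit updates. If the final weights are nonnegative, then so are all intermediate weights. We want block $r$ to add roughly $Q(g^{r+1}-g^r)$.

For each slot $i$, the adversary draws an independent uniform \emph{provisional} vector $X_i$, but observes it only partially. Let $\cA_i$ be the set of vectors consistent with the observations of slot $i$ so far. Let $\mu_i$ and $C_i$ be the mean and covariance matrix of the uniform distribution on the current $\cA_i$. The adversary also keeps a set $F\subseteq E$ of \emph{frozen} edges, initially empty.

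\begin{algorithm}[H]
\caption{Stage $r$ of the adversary, for $r=1,\dots,p$}
\begin{enumerate}
\item Run pass $r$ on the head and the provisional blocks $p,\dots,r$, and observe the state after each slot. Thus $\cA_i$ shrinks to those of its vectors that take the state before slot $i$ to the state after it.
\item In every slot $i$ of block $r$, observe $X_i(e)$ for all $e\in F$. Let $\bar C$ denote the current average of $C_i$ over this block. While some $e\notin F$ has $\bar C_{ee}<1-\theta$, add $e$ to $F$ and observe $X_i(e)$ throughout the block. Call the resulting set $F_r$.
\item Let $y=g^{r+1}-g^r$. For each slot $i$ of block $r$, independently draw a \emph{final} vector $x\in\cA_i$ with probability
\[
\frac1{|\cA_i|}\Big(1+\frac{\langle y,x-\mu_i\rangle}{2N}\Big).
\]
\item Complete pass $r$ on the final blocks $r-1,\dots,1$ and the tail.
\end{enumerate}
\end{algorithm}

The probabilities in Step 3 are nonnegative because $\|y\|_\infty\le1$, and they sum to one. The \emph{broken stream} uses the final vectors in all blocks. The \emph{joined stream} is the same, except that block $p$ keeps its provisional vectors.

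\begin{observation}\label{obs:adv}
The following hold.
\begin{enumerate}
\item The algorithm gives the same output on both streams.
\item At any time, conditioned on the layers, the observations and the final vectors drawn so far, the $X_i$ are independent and uniform on the sets $\cA_i$.
\item Steps 1 and 2 of stage $r$ depend on the layer assignment only through the layers $i$ with $|i|<r$.
\end{enumerate}
\end{observation}

\begin{proof}
A final vector of block $r$ causes the same transitions as the provisional vector in passes $1,\dots,r$. Later passes are simulated on the final vector itself. So the simulation is the true run of the algorithm on either stream, which proves (1). Each observation is a function of a single $X_i$, and this function is determined by earlier information. This proves (2).

The layers affect stage $r$, up to Step 2, only through Step 4 of earlier stages. For $r=1$ there are no such stages. For $r\ge2$ these steps read the tail and blocks $1,\dots,r-2$, which involve only $g^1,\dots,g^{r-1}$. This proves (3).
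\end{proof}

\begin{claim}\label{cl:frozen}
With probability at least $1/2$, we have $|F_p|\le\beta n^2$.
\end{claim}

\begin{proof}
Fix a block $r$. Let $f$ be the number of coordinates observed in it so far, and let $\Phi$ be the average of $N-f-\log_2|\cA_i|$ over its slots. All vectors in $\cA_i$ agree on these coordinates, so $\Phi\ge0$.

An observation decreases $\log_2|\cA_i|$, in expectation, by its entropy. A state has entropy at most $\sigma$, so $\E[\Phi]\le p\sigma$ before Step 2 of stage $r$. A coordinate with mean $\mu_i(e)$ has entropy at most $1-\mu_i(e)^2/2$, and the average of $\mu_i(e)^2$ over the block is $1-\bar C_{ee}$. Hence observing coordinate $e$ decreases $\Phi$ by at least $(1-\bar C_{ee})/2$ in expectation. This is always nonnegative, and exceeds $\theta/2$ for a newly frozen edge.

So each stage freezes at most $2p\sigma/\theta$ new edges in expectation. By~\eqref{eq:space}, $\E|F_p|\le2p^2\sigma/\theta\le\beta n^2/2$. Markov's inequality gives the claim.
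\end{proof}

\begin{claim}\label{cl:move}
With probability $1-o(1)$, the following holds for every $r$ and $e$. The sum of the final vectors of block $r$ at $e$, divided by $Q$, is within $\beta/(2p)$ of $g^{r+1}_e-g^r_e$ if $e\notin F_r$, and of $0$ if $e\in F_r$. The corresponding quantity for the provisional vectors is within $\beta/(2p)$ of $0$.
\end{claim}

\begin{proof}
Fix $r$. All averages are over the slots of block $r$, after Step 2. Let $\delta=1/(6Nn^2)$, so that $6\delta N\le\theta$ and $\delta^2T\ge n/9$. By Hoeffding's inequality, an average of $T$ independent $\pm1$ variables is within $\delta$ of its mean, except with probability $e^{-\Omega(n)}$.

Apply this to $X_i(e)$ and to $X_i(e)X_i(e')$, both unconditionally and under the conditioning of Observation~\ref{obs:adv}(2). The unconditional bound gives the statement about provisional vectors, as $T/Q=2N$. Comparing the two bounds shows that the average of $\mu_i(e)$ is within $2\delta$ of $0$. It also shows that the average second moment matrix of the sets $\cA_i$ is entrywise within $2\delta$ of the identity $I$. Therefore
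\[
0\preceq\bar C\preceq(1+2\delta N)I\preceq(1+\theta)I .
\]

The final vector of slot $i$ has mean $\mu_i+C_iy/(2N)$. By Hoeffding's inequality again, the sum of the final vectors divided by $Q$ is entrywise within $6\delta N\le\theta$ of $\bar Cy$.

If $e\in F_r$, then row $e$ of $\bar C$ is zero and we are done. Otherwise, row $e$ of $I-\bar C$ has squared norm
\[
1-2\bar C_{ee}+(\bar C^2)_{ee}\le1-2\bar C_{ee}+(1+\theta)\bar C_{ee}\le2\theta .
\]
By Observation~\ref{obs:adv}(3), we may apply Claim~\ref{cl:chaos} to this row. So $|(\bar Cy)_e-y_e|\le30\sqrt{2\theta}\ln n$, except with probability $n^{-10}$. The total error is at most $50\sqrt\theta\ln n=\beta/(2p)$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:st}]
With probability $1-o(1)$, every layer has at least $n/(4\ell)$ vertices. Fix an outcome in which this holds together with Claims~\ref{cl:frozen} and~\ref{cl:move}.

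The sets $F_r$ are nested, so the contributions of the blocks to an edge $e$ telescope until $e$ is frozen. In either stream, its final weight therefore lies in $[Qg^r_e,\,Q(g^r_e+2\beta)]$ for some $r$. In particular, both streams are valid. If $e\notin F_p$, then $r=p+1$ in the broken stream and $r=p$ in the joined stream.

In the broken stream, the cut formed by $s$ and the positive layers has weight at most
\[
Q(|F_p|+2\beta N)\le2\beta n^2Q=\frac{n^2Q}{200\alpha\ell^2}.
\]

For the joined stream, treat layers $\ell$ and $-\ell$ as one middle layer. In $g^p$, any two vertices in consecutive layers are joined with weight at least $1/2$. Choose $a=\lceil n/(4\ell)\rceil$ vertices in each layer, and send $Q/2$ units along every edge between chosen vertices of consecutive layers. This gives an $s$-$t$ flow of value $Qa^2/2$ that can violate only the capacities of frozen edges. So every $s$-$t$ cut has weight at least
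\[
Q\Big(\frac{n^2}{32\ell^2}-\beta n^2\Big)\ge\frac{n^2Q}{40\ell^2}.
\]
The two minimum cut values differ by a factor greater than $\alpha$, but the outputs are equal.
\end{proof}

\section{Deterministic Global Minimum Cut}\label{sec:global}

A \emph{local query} at a vertex $v$ returns the total weight of a specified set of edges incident to $v$. Let $L=C_0\lceil\log(nW)\rceil$ for a large constant $C_0$. This section proves the following.

\begin{theorem}\label{thm:abstract}
There is a deterministic algorithm that:
\begin{enumerate}
\item finds a global minimum cut using $O(L^7)$ rounds of $\tO(n)$ local queries and cut queries, and
\item uses $\tO(n)$ bits of memory, including the memory needed to decide whether an edge belongs to a query.
\end{enumerate}
\end{theorem}

The algorithm stores $L^{O(1)}$ objects of $\tO(n)$ bits each, such as partitions and lists of edges. Its large edge sets are never listed. Each is obtained by $L^{O(1)}$ removal steps, and the stored objects determine whether a step removes a given edge. Exhaustive searches over vertex sets, orderings and trees also fit in $\tO(n)$ bits.

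\begin{definition}[Estimate]
Let $F$ be a set of edges and $\mathcal S$ a family of vertex sets. A \emph{$\Delta$-estimate of $F$ for $\mathcal S$} is a function $U$, computable from memory in $\tO(n)$ space, such that
\[
U(S)\ge c_F(S)\ \text{ for all }S\subseteq V,\qquad U(S)\le c_F(S)+\Delta\ \text{ for all }S\in\mathcal S .
\]
\end{definition}

Estimates of disjoint edge sets can be added, and their errors add. Our goal is an accurate estimate of the whole graph for the minimum cuts. We will often need to find heavy edges.

\begin{claim}\label{cl:heavy}
Suppose that some edges at $v$, of total weight at most $k\theta$, are divided into groups with labels in $[n]$. All groups of weight at least $\theta$, and their weights, can be found in $O(\log n)$ rounds of $2k$ local queries.
\end{claim}

\begin{proof}
Descend the binary tree of labels, keeping only the nodes of weight at least $\theta$. At most $k$ nodes are kept on each level.
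\end{proof}

\subsection{Partitions and Bundles}\label{sec:partitions}

In Sections~\ref{sec:partitions}--\ref{sec:halving} we consider cuts that are not much heavier than a single vertex. We are given a graph on at most $n$ vertices, a number $d_0>0$, and known vertex weights $d$ satisfying
\[
d(v)\ge\max\{\deg(v),d_0\},\qquad D:=d(V)\le2^Ld_0 .
\]
Let $\kappa=2000L^2$ and $\tau=\kappa d_0$. Call $S$ \emph{small} if $c(S)\le\tau$. We use the parameters
\[
\eta=\frac1{1000L^2},\quad \xi=\frac{\eta}{16L},\quad J=\frac{73L}{\eta},\quad R=\frac{128J^2L}{\eta^2},\quad k=\frac{40R\kappa}{\xi\eta}+\frac{12}{\xi^3}.
\]
In these subsections, every round makes $L^{O(1)}$ local queries at each vertex.

Given a partition $\cP$ of $V$ and a set $S$, take from each part $P$ the one of $P\cap S$ and $P\setminus S$ with smaller $d$-weight, breaking ties by a fixed rule. The union of these sets is the \emph{minority} $M(S,\cP)$. The set $S\triangle M(S,\cP)$ is a union of parts. An edge inside a part crosses $S$ exactly when it has one endpoint in the minority.

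\begin{lemma}\label{lem:refine}
Let $\nu>0$, and let $\cF$ be a family of vertex sets whose membership can be decided from memory. Without queries, we can compute a partition $\cP$ such that:
\begin{enumerate}
\item $d(M(S,\cP))\le\nu$ for every $S\in\cF$, and
\item $\cP$ is the common refinement of the cuts formed by at most $DL/\nu$ members of $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $\{V\}$. While some $S\in\cF$ violates (1), refine the partition by $S$. Each minority vertex then moves to a part of at most half its previous weight. This happens at most $L$ times to any vertex.
\end{proof}

Orient every edge towards its larger endpoint, which we call its \emph{head}. The other endpoint is its \emph{tail}. A \emph{bundle} for $\cP$ is a set of edges with a common head whose tails lie in one part of $\cP$.

\begin{claim}\label{cl:bundle}
Let $F$ be a disjoint union of $\tO(n)$ bundles for $\cP$, of known weights, with all tails in a known set $Z$. Then we can compute a function $U$ such that for every $S$,
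\[
c_F(S)\le U(S)\le c_F(S)+2d(Z\cap M(S,\cP)).
\]
\end{claim}

\begin{proof}
Let $M=M(S,\cP)$. Place heads according to $S$ and tails according to $S\triangle M$, and add up the weights of the bundles that cross. This counts an edge correctly unless its tail is in $Z\cap M$. So the sum is within $d(Z\cap M)$ of $c_F(S)$. Let $U(S)$ be this sum plus $d(Z\cap M)$.
\end{proof}

\subsection{Deterministic Sampling}

Suppose we have a partition $\cC$ and a number $\nu$ such that
\begin{equation}\label{eq:scale}
R\tau\le\nu\le2^LR\tau,\qquad d(M(S,\cC))\le\nu\ \text{ for every small }S .
\end{equation}
A \emph{star} is a set of edges with a common head. We will give edges multipliers, and the \emph{scaled weight} of an edge is its weight times its multiplier.

\begin{lemma}\label{lem:sample}
Assume~\eqref{eq:scale}. Let $A$ be a set of edges inside the parts of $\cC$, with $w(A)>\eta D$. In $O(L^2)$ rounds we can find one of the following.
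\begin{enumerate}
\item[(a)] A set $Z$ of tails of edges in $A$ such that $d(Z)\ge\eta D/8$, and $d(Z\cap M(S,\cC))\le8\nu/(\eta R)$ for every small $S$.
\item[(b)] An explicit list of $\tO(n)$ edges of $A$ with their weights, divided into stars, each star having a multiplier of at most $\nu/(R\tau)$. A star with head $v$ has weight at least $\xi d(v)$. The total scaled weight is at least $\eta D/4$, and the edges with tail $u$ have scaled weight at most $2d(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=\lfloor\log_2(\nu/(R\tau))\rfloor\le L$, $A_0=A$ and $B_0=V$. Edges of $A_i$ have multiplier $2^i$ and heads in $B_i$. For $i=0,\dots,I$, do the following.
\begin{enumerate}
\item Every tail $u$ finds its edges in $A_i$ of scaled weight at least $d(u)/k$, and \emph{records} them with multiplier $2^i$. Let $A_i'$ be the rest of $A_i$. If $i=I$, stop.
\item For each function $h$ of Fact~\ref{fact:hash} and each $u$, use two local queries to compute
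\[
e_h(u)=2^i\sum_{(u,v)\in A_i'}h(v)\,w(uv).
\]
Choose the $h$ that minimizes $\sum_ue_h(u)^2/d(u)$.
\item For each $u$ with $|e_h(u)|>\xi d(u)$, drop all edges with tail $u$, including recorded ones.
\item The function $h$ splits $B_i$ in two. Let $B_{i+1}$ be the part of smaller $d$-weight. Let $A_{i+1}$ consist of the undropped edges of $A'_i$ with head in $B_{i+1}$.
\end{enumerate}

Let the \emph{load} of $u$ be the scaled weight of the recorded and current edges with tail $u$. It starts at no more than $d(u)$. Unless its edges are dropped, each iteration changes it by $\pm e_h(u)$. So it never exceeds $(1+L\xi)d(u)\le2d(u)$, and Claim~\ref{cl:heavy} implements Step 1.

The edges of $u$ in $A_i'$ have scaled weight below $d(u)/k$ each, and at most $2d(u)$ in total. Hence
\[
\E_h[e_h(u)^2]\le\frac{d(u)}k\cdot2d(u)+\frac{(2d(u))^2}k=\frac{6d(u)^2}{k}.
\]
The tails dropped in one iteration therefore have $d$-weight at most $6D/(k\xi^2)\le\xi D/2$. So an iteration decreases the total load by at most $2\xi D$, and the whole loop by at most $\eta D/8$.

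For each $i$ and $v\in B_i$, the surviving edges recorded in iteration $i$ with head $v$ form a \emph{recorded star}. For each $v\in B_I$, the edges of $A_I'$ with head $v$ form a \emph{light star}, whose weight we query. Delete every star whose weight is less than $\xi d(v)$, where $v$ is its head. Since $2^id(B_i)\le D$, this loses scaled weight at most $(I+2)\xi D\le\eta D/8$. Scaled weight at least $3\eta D/4$ remains. If the recorded stars hold at least $\eta D/4$ of it, we have outcome (b).

Otherwise the light stars hold at least $\eta D/2$. Let $Z$ be the set of tails $u$ whose edges in these stars have scaled weight at least $\eta d(u)/4$. Then $\eta D/2\le\eta D/4+2d(Z)$, so $d(Z)\ge\eta D/8$.

Fix a small $S$. Let $M=M(S,\cC)$, and let $Y$ be the set of heads of light stars that lie in $M$. An edge of these stars either crosses $S$ or has its tail in $M$. Therefore
\[
\xi d_0|Y|\le\tau+2^{-I}\cdot2d(M)\le5R\tau,
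\]
which gives $|Y|\le5R\kappa/\xi\le\eta k/8$. For $u\in Z\cap M$, the light edges from $u$ to $Y$ thus have scaled weight at most $\eta d(u)/8$. Its other edges in light stars have scaled weight at least $\eta d(u)/8$, and they all cross $S$. Summing over $u$ yields $\eta\, d(Z\cap M)/8\le2^I\tau\le\nu/R$. This is outcome (a).
\end{proof}

\subsection{Halving the Error}\label{sec:halving}

We turn outcome (b) into a \emph{virtual graph} as follows. Consider a star with multiplier $m$ and weight $a$, whose edge from $u$ has weight $a_u$. It puts weight $ma_ua_{u'}/a$ on every ordered pair $(u,u')$ of its tails, including $u=u'$. The virtual graph is the sum over all stars, and is stored through the stars. Its total weight is at least $\eta D/4$, and the pairs containing $u$ weigh at most $4d(u)$.

\begin{claim}\label{cl:virtual}
Every small $S$ cuts weight at most $2\nu/R$ in a virtual graph.
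\end{claim}

\begin{proof}
Suppose that the tails in $S$ carry weight $b$ of a star of weight $a$. The star contributes $2mb(a-b)/a\le2m\min\{b,a-b\}$. On whichever side its head lies, real edges of weight at least $\min\{b,a-b\}$ cross $S$. The stars are edge-disjoint, $m\le\nu/(R\tau)$, and $c(S)\le\tau$.
\end{proof}

\begin{algorithm}[H]
\caption{Covering an edge set $F$ by bundles}\label{alg:cover}
Set $A\gets F$. For $j=1,2,\dots$:
\begin{enumerate}
\item Let $\cF_j$ consist of the sets that cut weight at most $2\nu/R$ in each virtual graph built so far. Obtain $\cP_j$ from Lemma~\ref{lem:refine}, applied to $\cF_j$ with threshold $\mu=\eta\nu/(4J)$.
\item Using Claim~\ref{cl:heavy}, find all $v$ and $P\in\cP_j$ such that the edges of $A$ from $P$ to $v$ weigh at least $\xi d(v)/2$. Remove these bundles from $A$.
\item If $w(A)\le\eta D$, stop.
\item Apply Lemma~\ref{lem:sample} to $A$. In outcome (a), remove from $A$ all edges with tail in $Z$. They form one bundle for $\cC$ at each head, whose weight we query. In outcome (b), store the virtual graph $H_j$.
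\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:halve}
Assume~\eqref{eq:scale}, and let $F$ be a set of edges inside the parts of $\cC$. In $O(L^5)$ rounds we can find $F'\subseteq F$ with $w(F\setminus F')\le\eta D$, and an $\eta\nu$-estimate of $F'$ for the small sets.
\end{lemma}

\begin{proof}
We first show that Algorithm~\ref{alg:cover} stops within $J$ iterations. Suppose that it completes $J$ iterations without stopping. The sets $Z$ from different iterations are disjoint, so outcome (a) occurs at most $8/\eta$ times.

Let $\cQ_j$ be the common refinement of $\cP_j,\dots,\cP_J$, and let $\cQ_{J+1}=\{V\}$. Consider an iteration $j$ with outcome (b). After Step 2, no part of $\cP_j$ carries more than half the weight of any star. So $\cP_j$ separates at least half the weight of $H_j$, which is at least $\eta D/8$. In contrast, each later partition is formed by at most $DL/\mu$ sets, each of which cuts weight at most $2\nu/R$ in $H_j$. So $\cQ_{j+1}$ separates weight at most
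\[
J\cdot\frac{DL}{\mu}\cdot\frac{2\nu}R=\frac{\eta D}{16}.
\]
Hence pairs of $H_j$-weight at least $\eta D/16$ are together in $\cQ_{j+1}$ and apart in $\cQ_j$.

Each such pair contains a vertex whose part in $\cQ_j$ has at most half the $d$-weight of its part in $\cQ_{j+1}$. These vertices thus have total $d$-weight at least $\eta D/64$. A vertex can be among them for at most $L$ values of $j$. So outcome (b) occurs at most $64L/\eta$ times. Since $8/\eta+64L/\eta<J$, we have a contradiction.

Let $F'$ be the union of the removed bundles, and add up the functions given by Claim~\ref{cl:bundle}. By Claim~\ref{cl:virtual}, a small set belongs to every $\cF_j$. So Step 2 contributes error at most $2\mu$ per iteration. Step 4 contributes at most $16\nu/(\eta R)\le2\mu$. The total error is at most $4J\mu=\eta\nu$. There are $O(JL^2)=O(L^5)$ rounds.
\end{proof}

\begin{lemma}\label{lem:local}
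In $O(L^6)$ rounds we can find an edge set $F$ whose complement has weight at most $D/100$, and a $d_0$-estimate of $F$ for the small sets.
\end{lemma}

\begin{proof}
We maintain a set $F$ and a $\Delta$-estimate $U$ of it for the small sets, with $\Delta\ge\tau$. Initially $F$ contains all edges, $\Delta=\max\{D,\tau\}$, and $U$ is the constant $D$.

Put $\nu=\Delta/(2\eta)$. Apply Lemma~\ref{lem:refine} to $\{S:U(S)\le2\Delta\}$ with threshold $\nu$, obtaining $\cC$. This family contains all small sets, and its members satisfy $c_F(S)\le2\Delta$. Remove from $F$ the edges between different parts of $\cC$. They weigh at most $2\Delta\cdot DL/\nu=4\eta LD$.

If $\nu\ge R\tau$, then~\eqref{eq:scale} holds. Lemma~\ref{lem:halve} removes further weight at most $\eta D$, and gives an estimate with error $\eta\nu=\Delta/2$. This is at least $\eta R\tau\ge\tau$, so we halve $\Delta$ and repeat. There are at most $L+1$ repetitions, and they remove total weight at most $(L+1)\cdot5\eta LD\le D/100$.

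We end with $\nu<R\tau$. Let $m=R\kappa$. For small $S$, the minority $M=M(S,\cC)$ now has $d(M)\le md_0$, and hence $|M|\le m$. As $F$ lies inside the parts of $\cC$, every $S$ satisfies
\[
c_F(S)=\sum_{v\in M}\big(\deg_F(v)-w_F(v,M)\big),
\]
where $w_F(v,M)$ is the weight of the edges of $F$ between $v$ and $M$. Each $v$ queries $\deg_F(v)$ and finds its edges in $F$ of weight at least $d(v)/m^2$. Define $U(S)$ by the formula above, counting only these edges in $w_F(v,M)$. Then $U\ge c_F$, and the error on a small set is at most $\sum_{v\in M}m\cdot d(v)/m^2\le d_0$.
\end{proof}

\subsection{Estimating the Whole Graph}

We return to the input graph. For now, assume that $\lambda\ge1$ and that we know $\Lambda\in[\lambda,1.01\lambda]$. We would like to apply Lemma~\ref{lem:local} repeatedly to the edges not yet estimated. However, the degrees in this edge set may fall far below $\lambda$. The next lemma lets us group vertices to restore them.

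\begin{lemma}\label{lem:order}
Let $F$ be an edge set whose complement has weight $\rho$. Then $V$ can be partitioned into at most $1+4\rho/\lambda$ sequences such that every $S$ with $c_F(S)\le1.1\lambda$ separates at most $L$ pairs of consecutive vertices in total.
\end{lemma}

\begin{proof}
Start with $\{V\}$. While some part induces a subgraph of $(V,F)$ with a cut of weight less than $\lambda/4$, split it along that cut. Suppose this ends with $q\ge2$ parts. The edges between parts weigh at least $q\lambda/2$, and those in $F$ weigh less than $q\lambda/4$. So $q\le4\rho/\lambda$.

Each part with more than one vertex induces a graph with minimum cut at least $\lambda/4$. By Fact~\ref{fact:karger}, this graph has $n^{O(1)}$ cuts of weight at most $1.1\lambda$. Sample its unit edges with probability $\min\{1,4C\log n/\lambda\}$. By Fact~\ref{fact:karger} and a Chernoff bound, some sample is connected and has $O(\log n)$ edges across each of these cuts.

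List the part in depth-first order along a spanning tree of this sample. The number of consecutive pairs that a set separates is at most twice the number of tree edges it cuts. Finally, a set with $c_F(S)\le1.1\lambda$ splits at most four parts.
\end{proof}

\begin{lemma}\label{lem:whole}
In $O(L^7)$ rounds we can find a $(\Lambda/100)$-estimate of the set of all edges for the minimum cuts.
\end{lemma}

\begin{proof}
Let $d_0=\Lambda/(1000L^2)$, so that $\tau=2\Lambda$. We maintain an edge set $F$ and an estimate $U$ of it for the minimum cuts, with error at most $\Lambda/100$. Initially $F=\emptyset$ and $U=0$. Call the edges outside $F$ \emph{remaining}. In each phase, we query all remaining degrees and the total remaining weight $\rho$. If $\rho<d_0$, we add the constant $\rho$ to $U$ and finish.

Otherwise let $\cF=\{S:U(S)\le1.01\Lambda\}$. It contains all minimum cuts, and its members satisfy $c_F(S)\le1.1\lambda$. By exhaustive search, partition $V$ into at most $1+5\rho/\Lambda$ sequences such that each member of $\cF$ separates at most $L$ consecutive pairs. The search succeeds by Lemma~\ref{lem:order}.

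Divide the sequences into \emph{groups}. Each of the at most $2\rho/d_0$ vertices of remaining degree at least $d_0$ is a group by itself. These vertices break the sequences into runs. Cut each run greedily into intervals whose remaining degrees sum to a number in $[d_0,2d_0)$, where the last interval may be lighter. Give each group a weight $d$ equal to the larger of $d_0$ and its degree sum. There is at most one light group per run, so
\[
D\le2\rho+d_0\big(1+5\rho/\Lambda+2\rho/d_0\big)\le6\rho .
\]
In particular $D\le2^Ld_0$, by the choice of $L$.

Contract the groups in the graph of remaining edges. A local query at a group is a sum of local queries at its vertices. Apply Lemma~\ref{lem:local} to the contracted graph, obtaining an estimate $U'$. Let $F'$ consist of the remaining edges that $U'$ covers or that lie inside a group.

For $S\subseteq V$, let $\hat S$ be the union of the groups contained in $S$. Let $b(S)$ be the sum of the remaining degrees in the groups that $S$ splits. On any set of remaining edges, the cut weights of $S$ and $\hat S$ differ by at most $b(S)$. Hence $U'(\hat S)+b(S)\ge c_{F'}(S)$ for all $S$.

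A minimum cut $S$ splits at most $L$ groups, so $b(S)\le2Ld_0$. Thus $\hat S$ has weight at most $\lambda+b(S)\le\tau$ in the contracted graph, and is small. It follows that $U'(\hat S)+b(S)$ is an estimate of $F'$ for the minimum cuts, with error at most $d_0+4Ld_0\le5Ld_0$. Add it to $U$, and add $F'$ to $F$.

The remaining weight drops to at most $D/100\le\rho/2$. So there are at most $L$ phases, and the total error is at most $5L^2d_0+d_0\le\Lambda/100$.
\end{proof}

\subsection{Finding an Exact Minimum Cut}

The last step follows~\cite{Karger00,MN,GMW}. We include a proof to bound the number of rounds.

\begin{lemma}\label{lem:exact}
Let $\cF$ be a family of cuts of weight at most $1.1\lambda$ that contains a minimum cut, and whose membership can be decided from memory. Then a minimum cut can be found in $O(\log n)$ rounds of $\tO(n)$ cut queries.
\end{lemma}

\begin{proof}
Double every edge and apply Fact~\ref{fact:nw}. A random one of the $\lambda$ trees crosses a given cut of $\cF$ at least once, and at most $2.2$ times in expectation. So it crosses at most twice with probability at least $0.4$. Since $|\cF|=n^{O(1)}$, greedy exhaustive search finds $O(\log n)$ trees on $V$ such that each cut of $\cF$ crosses one of them at most twice. We process these trees in parallel.

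Fix a tree. For each tree edge $e$, query the weight $c_e$ of the cut that crosses only $e$. For distinct tree edges $e$ and $f$, let $X_e^f$ be the side of $e$ that does not contain $f$. The cut crossing exactly $e$ and $f$ has weight
\begin{equation}\label{eq:pair}
c_e+c_f-2w(X_e^f,X_f^e).
\end{equation}
Call $e$ and $f$ \emph{partners} if this cut is in $\cF$. Since $c_e,c_f\ge\lambda$, partners satisfy $w(X_e^f,X_f^e)\ge0.45c_e$. So among the partners $f$ on one side of $e$, no three have pairwise disjoint sets $X_f^e$. These sets are nested or disjoint, so all partners of $e$ lie on at most four tree paths.

Partition the tree edges into heavy paths, so that any tree path shares edges with $O(\log n)$ of them~\cite{ST}. For heavy paths $P$ and $P'$, possibly equal, call an edge of either one \emph{relevant} if it has a partner in the other. Each edge is relevant for $O(\log n)$ pairs of paths.

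We cover the pairs of edges from $P$ and $P'$ by pairs of edge-disjoint subpaths that lie on a common tree path. If $P\ne P'$, split each at its vertex nearest to the other, which gives at most four pairs. If $P=P'$, pair its two halves and recurse inside each half.

For one pair of subpaths, list the relevant edges $e_1,e_2,\dots$ and $f_1,f_2,\dots$, each list moving away from the other subpath. Their far sides form chains $X_1\supseteq X_2\supseteq\cdots$ and $Y_1\supseteq Y_2\supseteq\cdots$, with $X_1\cap Y_1=\emptyset$. Let $m_{ij}$ be the weight of the cut crossing $e_i$ and $f_j$. By~\eqref{eq:pair}, for $i<i'$ and $j<j'$,
\[
m_{ij}+m_{i'j'}-m_{ij'}-m_{i'j}=-2w(X_i\setminus X_{i'},\,Y_j\setminus Y_{j'})\le0 .
\]
Hence the position of the leftmost minimum of row $i$ is nondecreasing in $i$. Query the middle row, and recurse in parallel on the two submatrices that can contain the other row minima. This takes $O(\log n)$ rounds, each with a number of queries linear in the number of rows and columns.

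All the matrices together have $\tO(n)$ rows and columns. The lightest cut queried is a minimum cut.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Multiply all weights by $n$, and add weight $1$ along a fixed Hamiltonian path. The new graph is connected, its queries are easy to simulate, and each of its minimum cuts is a minimum cut of $G$.

Try the $O(L)$ possible values $\Lambda=\lfloor1.01^j\rfloor$ in parallel. For each, compute $U$ by Lemma~\ref{lem:whole}, and apply Lemma~\ref{lem:exact} to
\[
\cF=\{\emptyset\ne S\subsetneq V:U(S)\le1.01\Lambda\}.
\]
Abort a run if a search fails or if it exceeds the stated resource bounds. Every completed run reports a cut and its exact weight, and we return the lightest. Some guess lies in $[\lambda,1.01\lambda]$. For this guess, $\cF$ contains all minimum cuts and only cuts of weight at most $1.1\lambda$, so its run returns a minimum cut.
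\end{proof}

\section{Streaming and Cut Query Models}\label{sec:models}

\subsection{Streaming}

Every query of Theorem~\ref{thm:abstract} asks for the total weight of an edge set whose membership can be decided from memory. We answer a whole round in one pass by keeping a counter for each query. The counters are kept modulo a number larger than the total final weight, so each needs $O(L)$ bits. This proves Theorem~\ref{thm:global}.

\subsection{Cut Query}

A local query from $v$ to a set $X\not\ni v$ takes three cut queries, because
\[
2w(v,X)=c(\{v\})+c(X)-c(X\cup\{v\}).
\]
So Theorem~\ref{thm:abstract} gives the first part of Theorem~\ref{thm:query}.

For the second part, take a deterministic algorithm that makes $q$ cut queries in $p$ rounds. Simulate it in $p$ passes, storing only the answers so far and the current counters. These take $O(q\log n)$ bits. The stored answers determine the next queries, and the proof of Theorem~\ref{thm:st} allows arbitrary transitions. That theorem therefore gives $q=\Omega(n^2/(\alpha^3p^{10}\log^3n))$.

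\end{document}
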